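\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corollary*}{Corollary}

\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sT}{\mathsf T}
\newcommand{\TSat}{\mathsf T_g^{\mathrm{Sat}}}
\newcommand{\ASat}{\mathcal A_g^{\mathrm{Sat}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}
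\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Normality of the Torelli locus and the Wahl map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textit{2020 Mathematics Subject Classification}: Primary: 14H42; Secondary: 14H15, 14K10, 11F46\\
\textit{Keywords}: Torelli locus, Satake compactification, Normality, Wahl map, Modular forms}

\begin{abstract}
By a theorem of Oort and Steenbrink, the locus of Jacobians of smooth complex curves of genus $g$ is normal. We prove that its closure in $\cA_g$ is normal if and only if $g\leq 4$. In particular, the Satake compactification of $\cM_g$ is not normal for $g\geq5$. More precisely, we determine all the normal points of the closure in the Siegel space. At the product of an abelian surface with the Jacobian of a curve $C$ of genus at least $3$, normality is equivalent to the surjectivity of the Wahl map of $C$. As an application, we find the order of growth of the space of Teichm\"uller modular forms modulo Siegel modular forms.
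\end{abstract}

\maketitle

\section*{Introduction}

Let $\fh_g$ be the Siegel upper half space and let $\cJ_g\subset\fh_g$ be the closure of the set of period matrices of compact Riemann surfaces of genus $g$, with its reduced structure. Its points represent products of Jacobians. The image $\sT_g$ of $\cJ_g$ in the coarse moduli space $\cA_g=\fh_g/\Sp(2g,\bZ)$ is the \textit{Torelli locus}. The closure $\TSat$ of $\sT_g$ in the Satake compactification $\ASat$ is the \textit{Satake compactification of $\cM_g$}.

Oort and Steenbrink \cite{OS} proved that $\cJ_g$ and $\sT_g$ are normal at the Jacobian of every smooth curve. Less is known along the products. Hain \cite{Hai99,Hai06} described the normal cones along the top strata of products and observed that $\cJ_g$ is singular there for $g\geq4$. For the geometry of related loci near products of elliptic curves, see \cite{GSM}. To our knowledge, it has not been decided whether $\sT_g$ and $\TSat$ are normal. When a normal model is needed, one passes to the normalization, as in \cite{Ich}, or to a Stein factorization, as in \cite{Hai06}. The question cannot be settled by counting branches: the Torelli map from curves of compact type has connected fibres, so $\sT_g$ is unibranch.

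The answer involves the \textit{Wahl map} of a smooth curve $C$,
$$\gamma_C:{\textstyle\bigwedge^2}H^0(K_C)\to H^0(K_C^3),\qquad \alpha\wedge\beta\mapsto \alpha\, d\beta-\beta\, d\alpha .$$
Our main result lists the normal points of $\cJ_g$ (see Theorem \ref{THM:MAIN}).

\begin{thmA}
Let $g\geq5$, let $x\in\cJ_g$, and let $JC$ be an indecomposable factor of maximal dimension $h$ of the corresponding principally polarized abelian variety. Then $\cJ_g$ is normal at $x$ if and only if one of the following holds:
\begin{enumerate}[(a)]
\item $h=g$;
\item $h=g-1$ and $C$ is not hyperelliptic;
\item $h=g-2$ and $\gamma_C$ is surjective.
\end{enumerate}
\end{thmA}

A finite quotient of a non normal germ can be normal, so the statement for $\sT_g$ is not a formal consequence of this one. We prove the following (see Theorem \ref{THM:COARSE}).

\begin{thmB}
The Torelli locus $\sT_g$ is normal if and only if $g\leq4$. For $g\geq5$ its non normal locus has codimension $3$, and in particular $\TSat$ is not normal.
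\end{thmB}

Wahl \cite{Wah} discovered that $\gamma_C$ is not surjective when $C$ is a hyperplane section of a K3 surface. Arbarello, Bruno and Sernesi \cite{ABS} proved that a Brill--Noether--Petri curve of genus at least $12$ lies on a polarized K3 surface, or on a limit of such surfaces, exactly when $\gamma_C$ is not surjective. By Theorem A, this property can be read from the singularities of $\cJ_g$.

\begin{corollary*}
Let $C$ be a Brill--Noether--Petri curve of genus $h\geq12$ and let $B$ be any principally polarized abelian surface. Then $C$ lies on a polarized K3 surface, or on a limit of such surfaces, if and only if $\cJ_{h+2}$ is not normal at a period matrix of $B\times JC$.
\end{corollary*}

The proofs use the boundary divisors contracted by the period map. A function on the normalization gives a function defined near a compact fibre of this map. Its leading term along a contracted divisor is therefore a global section of a power of the conormal bundle, that is, a tensor of pluricanonical forms. Along the top strata every such section occurs, because the conormal bundle is positive on the fibre. An order by order argument of this kind, along the divisor of elliptic tails, is used for $1$-forms by Favale, Pirola and Torelli \cite{FPT}. We then use Yamada's variational formulas \cite{Yam} to find which leading terms come from functions of the periods. The Wahl map arises from the $2\times2$ minors of the off-diagonal block of the period matrix. The most delicate case is that of two elliptic factors, where the fibre is reducible and two orders of vanishing must be controlled together.

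Our last result concerns modular forms. A Teichm\"uller modular form of weight $k$ is a section of the $k$-th power of the Hodge line bundle on the moduli stack of curves. Siegel modular forms pull back to Teichm\"uller modular forms, and not all of the latter arise in this way (see Carpi and Codogni \cite[Section 10.3]{CC}). A failure in some weights is compatible with normality, as happens in genus $3$ for odd weights. For $g\geq5$ we show that it persists in all large and divisible weights, and we measure it (see Theorem \ref{THM:FORMS}).

\begin{thmC}
Let $g\geq5$. There is $m>0$ such that, for $n$ large, the pull-backs of Siegel modular forms of weight $mn$ have codimension $p(n)$ in the space of Teichm\"uller modular forms of that weight, where $p$ is a polynomial of degree exactly $3g-6$.
\end{thmC}

The analogous comparison for the hyperelliptic locus in genus $3$, where several sheets meet along the products, is carried out in \cite{Hyp}.

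Two points are left open. For $\sT_g$ we prove the criterion of Theorem A at all points except certain products involving curves with automorphisms (see Question \ref{QUE:AUT}). Moreover, we do not classify the normal points of $\TSat$ outside $\cA_g$, so we make no claim on $\sT_4^{\mathrm{Sat}}$.

\section{Functions along the fibres of the period map}
\label{SEC:FUNCTIONS}

We work over $\bC$ with the analytic topology. Curves of genus $1$ and $2$ are counted as hyperelliptic. A \textit{framing} of a curve is a symplectic basis of its first integral homology group.

Let $\cX_{g,n}$ be the moduli space of framed stable $n$-pointed curves of compact type and genus $g$. We refer to \cite[Section 2]{Hai06} and \cite{ACG} for the following facts. The space $\cX_{g,n}$ is a complex manifold, locally the base of a universal deformation, and the singular curves form a normal crossing divisor. The period map
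$$P:\cX_g\to\fh_g$$
is proper and $\Sp(2g,\bZ)$-equivariant, with image $\cJ_g$. It is an isomorphism for $g=2$, and we set $\cX_1=\cX_{1,1}=\fh_1$. For $g\geq3$ its general fibre is a free orbit of $\sigma=-1\in\Sp(2g,\bZ)$.

Assume $g\geq3$. Fix $x\in\cJ_g$, let $A$ be the corresponding principally polarized abelian variety and let $G=\Aut(A)$ be the stabilizer of $x$. The local ring of $\sT_g$ at $[A]$ is $\cO_{\cJ_g,x}^G$. Hence, if $\cJ_g$ is normal at $x$, then $\sT_g$ is normal at $[A]$.

The indecomposable factors of $A$ are unique and are Jacobians of smooth curves. By the precise form of Torelli's theorem, a point of $P^{-1}(x)$ is a stable curve whose components of positive genus are identified with these curves, compatibly with the framing up to a sign on each factor. The sign is well defined on a non hyperelliptic factor, and can be taken to be $+$ on the others. The points with given signs form a compact set. This set is connected, since by moving the attaching points one can make all the components of positive genus into tails. Thus the connected components of $P^{-1}(x)$ are indexed by the signs, and $G$ permutes them transitively.

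Let $F$ be one of these components and let $G_F\subset G$ be its stabilizer. Denote by $R$ the ring of germs along $F$ of holomorphic functions on $\cX_g$, set $\cO=\cO_{\fh_g,x}$ and consider the pull-back
$$\rho:\cO\to R .$$
The ring $R$ is a local ring of the Stein factorization of $P$. It is thus a normal analytic algebra of dimension $3g-3$, finite over $\cO$.

\begin{lemma}
\label{LEM:CRITERION}
The following hold.
\begin{enumerate}[(a)]
\item If $A$ has exactly one non hyperelliptic factor, then $\cJ_g$ is normal at $x$ if and only if $\rho$ is surjective.
\item If $\sT_g$ is normal at $[A]$, then $R^{G_F}=\rho(\cO^G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $P^{-1}(x)=F\sqcup\sigma F$ and $P\circ\sigma=P$. So a suitable neighborhood of $F$ maps properly and bimeromorphically onto a neighborhood of $x$ in $\cJ_g$. Therefore $\cO_{\cJ_g,x}=\rho(\cO)$, and $R$ is its normalization.

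(b) Let $f\in R^{G_F}$. It extends to a $G$-invariant function on $P^{-1}(U)$, for a small $G$-stable neighborhood $U$ of $x$. By Torelli's theorem, the proper map $P^{-1}(U)/G\to\sT_g\cap(U/G)$ is bimeromorphic. By normality $f$ descends to the target. It is then the restriction of a germ of function on $U/G$, that is, of an element of $\cO^G$. The other inclusion is clear.
\end{proof}

The surjectivity of $\rho$ can be tested by approximation at a single point of $F$.

\begin{lemma}
\label{LEM:APPROX}
Let $\xi\in F$. Assume that for all $f\in R$ and $n\geq0$ there is $\Phi\in\cO$ such that $f-\rho(\Phi)$ vanishes at $\xi$ to order at least $n$. Then $\rho$ is surjective.
\end{lemma}

\begin{proof}
We first show that the map of completions $\widehat R\to\widehat\cO_{\cX_g,\xi}$ is injective. Let $t=(t_1,\dots,t_{3g-3})$ be a system of parameters of $R$. Since $P$ is generically finite, the Jacobian determinant of $t$ is a non zero germ at $\xi$. Hence $\bC[[t]]\to\widehat\cO_{\cX_g,\xi}$ is injective: by the chain rule, its kernel is a proper ideal stable under all partial derivatives. Since $R$ is a normal analytic algebra, $\widehat R$ is a domain, and it is finite over $\bC[[t]]$. So every non zero ideal of $\widehat R$ meets $\bC[[t]]$ non trivially, and the claim follows.

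Let $I_n\subset\widehat R$ be the inverse image of the $n$-th power of the maximal ideal of $\widehat\cO_{\cX_g,\xi}$. We have shown that $\bigcap I_n=0$. By Chevalley's lemma \cite{Che}, in a complete Noetherian local ring a decreasing sequence of ideals with zero intersection is eventually contained in any given power of the maximal ideal. If $\fm$ is the maximal ideal of $\cO$, then $\fm\widehat R$ contains such a power. Thus $I_n\cap R\subset\fm\widehat R\cap R=\fm R$ for $n$ large. The assumption gives $R=\rho(\cO)+\fm R$, and we conclude by Nakayama's lemma.
\end{proof}

\subsection{Leading terms along a contracted divisor}
\label{SUBS:LEADING}

Write $g=e+h$ with $e\geq1$ and $h\geq3$, and write the points of $\fh_g$ in blocks as
$$\begin{pmatrix}\Omega_1&Z\\ Z^t&\Omega_2\end{pmatrix},\qquad \Omega_1\in\fh_e,\quad \Omega_2\in\fh_h .$$
From now on $x=\diag(x_1,x_2)$, where $x_1$ and $x_2$ are the period matrices of framed curves $C_1$ and $C$ of genus $e$ and $h$. Both curves are smooth, except that in Section \ref{SEC:NORMAL} we also allow $C_1$ to be a union of two elliptic curves. We take for $F$ the component containing the framed curves obtained by gluing $C_1$ to $C$.

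Let $S_1\subset\cX_e$ and $S\subset\cX_h$ be small neighborhoods of $C_1$ and $C$, which we shrink whenever necessary. Let $\cC_1\to S_1$ and $\cC\to S$ be the restrictions of $\cX_{e,1}\to\cX_e$ and $\cX_{h,1}\to\cX_h$. These are the universal curves, except that $\cC_1=S_1$ for $e=1$. We denote by $K_1$ and $K$ the cotangent line bundles at the marked point, and by $V_k$ and $W_k$ the direct images of $K_1^k$ on $S_1$ and of $K^k$ on $S$. They are locally free and commute with base change. The normalized differentials give frames $\omega=(\omega_1,\dots,\omega_e)^t$ of $V_1$ and $\eta=(\eta_1,\dots,\eta_h)^t$ of $W_1$.

Gluing identifies $\cC_1\times\cC$ with an open subset $D$ of a smooth boundary divisor of $\cX_g$, and the conormal bundle of $D$ is $K_1\boxtimes K$. If $f\in R$ and $\ord_Df\geq k$, the class of $f$ in $\cO_D(-kD)$ is a germ of section
$$\ini_k(f)\in V_k\boxtimes W_k$$
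at the point $(C_1,C)\in S_1\times S$. We call it the \textit{leading term} of $f$ in degree $k$. It vanishes if and only if $\ord_Df>k$.

\begin{lemma}
\label{LEM:LIFT}
Assume that $C_1$ is smooth and let $k\geq1$. Then every germ of section of $V_k\boxtimes W_k$ is the leading term of some $f\in R$ with $\ord_Df\geq k$.
\end{lemma}

\begin{proof}
Here $F$ is a fibre of $D\to S_1\times S$: it is $C_1\times C$ if $e\geq2$, and $C$ if $e=1$. For a coherent sheaf $\mathcal G$ defined near $F$, write $\mathbf H^i(\mathcal G)$ for the direct limit of its cohomology groups on the neighborhoods of $F$. Consider the exact sequences
\begin{equation}
\label{EQ:SEQ}
0\to\cO_{\cX_g}(-(j+1)D)\to\cO_{\cX_g}(-jD)\to K_1^j\boxtimes K^j\to0 .
\end{equation}
The restriction of $\cO_{\cX_g}(-D)$ to $F$ is ample, so this line bundle is relatively ample for $P$ near $F$. By relative Serre vanishing \cite[Chapter IV]{BS}, we have $\mathbf H^1(\cO_{\cX_g}(-jD))=0$ for $j$ large. For $j\geq2$ the restriction of $K_1^j\boxtimes K^j$ to $F$ has no $H^1$ by the K\"unneth formula, so $\mathbf H^1(K_1^j\boxtimes K^j)=0$ by base change. Descending induction on $j$ in \eqref{EQ:SEQ} gives $\mathbf H^1(\cO_{\cX_g}(-jD))=0$ for all $j\geq2$. The statement follows from \eqref{EQ:SEQ} with $j=k$.
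\end{proof}

We now recall the behaviour of the periods near $D$. Take a point $(p,q)\in D$ at which both curves are smooth, and local coordinates $u$ and $v$ centered at $p$ and $q$. Plumbing by $uv=\varepsilon$ gives an arc $X_\varepsilon$ in $\cX_g$ transverse to $D$. The formulas of Yamada \cite{Yam}, in the form given in \cite[Section 3.2]{MT}, yield
\begin{equation}
\label{EQ:YAMADA}
\begin{aligned}
Z(X_\varepsilon)&=c_1\varepsilon\,\omega\eta^t+c_2\varepsilon^2\,\dot\omega\dot\eta^t+O(\varepsilon^3),\\
\Omega_1(X_\varepsilon)&=\Omega_1(X_0)+O(\varepsilon^2),\\
\Omega_2(X_\varepsilon)&=\Omega_2(X_0)+\alpha\varepsilon^2\,\eta\eta^t+\beta\varepsilon^3(\eta\dot\eta^t+\dot\eta\eta^t)+O(\varepsilon^4).
\end{aligned}
\end{equation}
Here the differentials are written in the coordinates $u,v$ and evaluated at the origin, and a dot denotes the derivative. The constants $c_1,c_2$ are universal and non zero, while the scalars $\alpha,\beta$ depend on the first curve and on $u$.

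The order of $f\in R$ along $D$ and its leading term can be read on these arcs. In particular
\begin{equation}
\label{EQ:INZ}
\ini_1(Z_{ij})=c_1\,\omega_i\otimes\eta_j .
\end{equation}
For $e=2$, let $w=\omega_1d\omega_2-\omega_2d\omega_1\in V_3$ be the Wronskian. Let $\gamma:\bigwedge^2W_1\to W_3$ be the Wahl map of the family $\cC$. By \eqref{EQ:YAMADA} and the Cauchy--Binet formula, the $2\times2$ minors of $Z$ have order at least $3$ along $D$, and
\begin{equation}
\label{EQ:INMINOR}
\ini_3(Z_{1j}Z_{2l}-Z_{1l}Z_{2j})=c_1c_2\,w\otimes\gamma(\eta_j\wedge\eta_l).
\end{equation}
By continuity, \eqref{EQ:INZ} and \eqref{EQ:INMINOR} also hold when $C_1$ is singular.

Finally, we will use two classical facts (see \cite{ACGH,ACG}). First, under the natural isomorphism $\Omega^1_S\simeq W_2$, the differential of the period $(\Omega_2)_{jl}$ is $\eta_j\eta_l$, up to a universal non zero constant. Second, if $C$ is not hyperelliptic, the multiplication maps $\Sym^kW_1\to W_k$ are surjective (Noether's theorem). In this case $S\to\fh_h$ is an embedding.

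\section{Non normal points}
\label{SEC:NONNORMAL}

In this section $C_1$ is smooth. The elements $\iota_1=(-1,1)$ and $\iota=(1,-1)$ of $\Sp(2e,\bZ)\times\Sp(2h,\bZ)$ belong to $G$, and both act on $\fh_g$ by $Z\mapsto-Z$. So every $\Phi\in\cO^G$ is even in $Z$. Any germ which is even in $Z$ can be written as
\begin{equation}
\label{EQ:EVEN}
\Phi=\Phi_0(\Omega_1,\Omega_2)+Q(Z,Z)+O(|Z|^4),
\end{equation}
where $Q$ is a symmetric bilinear form depending holomorphically on $(\Omega_1,\Omega_2)$. We will exhibit leading terms which such germs cannot have. We often use that the non normal locus is closed. By abuse of notation, a product of subsets of $\cA_e$ and $\cA_h$ stands for its image in $\cA_g$.

\subsection{Two factors of dimension at least three}

\begin{proposition}
\label{PROP:PARITY}
If $e,h\geq3$, then $\sT_g$ is not normal at any point of $\sT_e\times\sT_h$.
\end{proposition}

\begin{proof}
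We may assume that $C_1$ and $C$ are not isomorphic and have no non trivial automorphisms. Then $G=\{1,\iota_1,\iota,\sigma\}$ acts simply transitively on the four components of $P^{-1}(x)$, so $G_F$ is trivial. By \eqref{EQ:YAMADA} and \eqref{EQ:EVEN}, every $\Phi\in\cO^G$ satisfies $\Phi(X_\varepsilon)=\Phi(X_0)+O(\varepsilon^2)$. The function $Z_{11}$ does not have this property, by \eqref{EQ:INZ}. Hence $R^{G_F}\neq\rho(\cO^G)$, and Lemma \ref{LEM:CRITERION}(b) applies.
\end{proof}

\subsection{A factor of dimension at most two}

For $e\leq2$ the involution $\iota_1$ preserves $F$, acts trivially on $S_1\times S$ and sends $\omega$ to $-\omega$. The previous obstruction disappears, and we have to look at orders two and three.

\begin{lemma}
\label{LEM:LOWORDER}
Let $e\leq2$ and let $\Phi\in\cO$ be even in $Z$, with $f=\rho(\Phi)$ vanishing on $D$. Then:
\begin{enumerate}[(a)]
\item $\ord_Df\geq2$, and $\ini_2(f)$ is in the image of $V_2\boxtimes\Sym^2W_1$;
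\item if $e=2$ and $\ord_Df\geq3$, then $\ini_3(f)=w\otimes\gamma(\ell)$ for some germ $\ell$ of $\cO_{S_1}\boxtimes\bigwedge^2W_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Phi$ as in \eqref{EQ:EVEN}. The function $\Phi_0$ vanishes on the image of $S_1\times S$, and $S_1$ is open in $\fh_e$. So at a point of this image we have $d\Phi_0=\sum N_{jl}\,d(\Omega_2)_{jl}$, for a symmetric matrix $N$ such that the quadratic differential $\eta^tN\eta$ is zero. Differentiating along the curve, we get $\eta^tN\dot\eta=0$. By \eqref{EQ:YAMADA}, it follows that $\Phi_0(X_\varepsilon)=O(\varepsilon^4)$. Along the arc the coefficients of $Q$ vary by $O(\varepsilon^2)$. Therefore
\begin{equation}
\label{EQ:EXPANSION}
f(X_\varepsilon)=c_1^2\varepsilon^2\,Q(\omega\eta^t,\omega\eta^t)+2c_1c_2\varepsilon^3\,Q(\omega\eta^t,\dot\omega\dot\eta^t)+O(\varepsilon^4),
\end{equation}
with $Q$ evaluated at $X_0$. This proves (a).

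Let $e=2$ and fix a basis $b_1,b_2,b_3$ of the symmetric bilinear forms on $\bC^2$. According to the decomposition
$$\Sym^2(\bC^2\otimes\bC^h)=(\Sym^2\bC^2\otimes\Sym^2\bC^h)\oplus({\textstyle\bigwedge^2}\bC^2\otimes{\textstyle\bigwedge^2}\bC^h),$$
we can write
$$Q(yz^t,y'z'^t)=\sum_{i=1}^3b_i(y,y')B_i(z,z')+\det(y,y')L(z,z'),$$
with $B_i$ symmetric and $L$ alternating, all depending holomorphically on the point of $S_1\times S$. The sections $b_i(\omega,\omega)$ are a frame of $V_2$. So $\ini_2(f)=0$ implies that the $B_i(\eta,\eta)$ vanish identically, and then so do the $B_i(\eta,\dot\eta)$. Now \eqref{EQ:EXPANSION} gives $\ini_3(f)=2c_1c_2\,w\otimes L(\eta,\dot\eta)$, which proves (b).
\end{proof}

\begin{proposition}
\label{PROP:HYPER}
Let $e\leq2$ and let $C$ be hyperelliptic of genus $h\geq4$. Then $\sT_g$ is not normal at any point of $\cA_e\times\{JC\}$.
\end{proposition}

\begin{proof}
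We may assume that $C_1$ is general and that $C$ is a general hyperelliptic curve. Then $G=G_F$ is generated by $\iota_1$ and $\iota$. The fixed locus of $\iota$ on $S$ is the hyperelliptic locus, of codimension $h-2\geq2$. Choose coordinates $t_1,\dots,t_{2h-1},y_1,\dots,y_{h-2}$ on $S$, centered at $C$, such that $\iota(t,y)=(t,-y)$. Using $\Omega_S^1\simeq W_2$, consider the $G$-invariant section
$$\theta=\omega_1^2\otimes(y_1dy_2-y_2dy_1)\in V_2\boxtimes W_2 .$$
By Lemma \ref{LEM:LIFT}, $\theta=\ini_2(f)$ for some $f\in R$. After averaging, $f$ is $G$-invariant.

Assume that $\sT_g$ is normal at $[A]$. By Lemmas \ref{LEM:CRITERION}(b) and \ref{LEM:LOWORDER}(a), the form $y_1dy_2-y_2dy_1$ is in the image of $\Sym^2W_1\to\Omega_S^1$. This image is generated by the differentials of the periods, which are $\iota$-invariant functions. It is thus contained in the submodule generated by the $dt_i$ and the $d(y_jy_l)$. For an element of this submodule, the coefficients of $y_1dy_2$ and $y_2dy_1$ in the Taylor expansion at the origin are equal. This is a contradiction.
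\end{proof}

\begin{proposition}
\label{PROP:WAHL}
Let $e=2$ and let $C$ be a non hyperelliptic curve such that $\gamma_C$ is not surjective. Then $\cJ_g$ is not normal at any point of $\fh_2\times\{x_2\}$. If moreover $\Aut(C)$ is trivial, then $\sT_g$ is not normal at any point of $\cA_2\times\{JC\}$.
\end{proposition}

\begin{proof}
We may assume that $C_1$ is general. Choose a germ $c$ of $W_3$ whose value at $C$ is not in the image of $\gamma_C$. The section $w\otimes c$ is $\iota_1$-invariant. By Lemma \ref{LEM:LIFT} and averaging, it is the leading term of an $\iota_1$-invariant $f\in R$ with $\ord_Df=3$.

If $f=\rho(\Phi)$, after averaging we can take $\Phi$ even in $Z$, and this contradicts Lemma \ref{LEM:LOWORDER}(b). So $f\notin\rho(\cO)$, and the first statement follows from Lemma \ref{LEM:CRITERION}(a). If $\Aut(C)$ is trivial, then $G_F=\{1,\iota_1\}$, and the second follows from Lemma \ref{LEM:CRITERION}(b).
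\end{proof}

When $C$ has automorphisms, the function $f$ above might be lost by averaging over $G_F$. This leads to the following question.

\begin{question}
\label{QUE:AUT}
Is there a non hyperelliptic curve $C$ such that $\gamma_C$ is not surjective and $\sT_{h+2}$ is normal at some point of $\cA_2\times\{JC\}$?
\end{question}

\section{Normal points of the Torelli locus}
\label{SEC:NORMAL}

The aim of this section is to prove the following theorem and to derive its consequences.

\begin{theorem}
\label{THM:MAIN}
Let $g\geq5$, let $x$ be any point of $\cJ_g$, and let $JC$ be an indecomposable factor of maximal dimension $h$ of the corresponding abelian variety. Then $\cJ_g$ is normal at $x$ if and only if $h=g$, or $h=g-1$ and $C$ is not hyperelliptic, or $h=g-2$ and $\gamma_C$ is surjective.
\end{theorem}

In the next two subsections we keep the notation of Subsection \ref{SUBS:LEADING}, with $e\leq2$ and $C$ not hyperelliptic. Then $S_1\times S\to\fh_e\times\fh_h$ is an embedding. So every germ of function on $S_1\times S$ is the restriction of a function of $(\Omega_1,\Omega_2)$.

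\subsection{One tail of genus at most two}

For $e=2$ and $k\geq0$, consider the following sections of $V_k$:
\begin{equation}
\label{EQ:MONOMIALS}
\mu_{a,b}=
\begin{cases}
\omega_1^a\omega_2^b & \text{if } a+b=k,\quad a,b\geq0,\\
w\,\omega_1^{a-1}\omega_2^{b-1} & \text{if } a+b=k-1,\quad a,b\geq1.
\end{cases}
\end{equation}
On a smooth curve of genus $2$ the Wronskian vanishes exactly at the six Weierstrass points, and the canonical ring is $\bC[\omega_1,\omega_2]\oplus w\,\bC[\omega_1,\omega_2]$. Hence the sections \eqref{EQ:MONOMIALS} are a frame of $V_k$ on the locus of smooth curves.

\begin{lemma}
\label{LEM:MONOMIALS}
Let $e=2$, with $C_1$ possibly singular, and assume that $\gamma_C$ is surjective. Let $\mu_{a,b}$ be as in \eqref{EQ:MONOMIALS} and let $c$ be a germ of $\cO_{S_1}\boxtimes W_k$. Then there is $\Phi\in\cO$ such that:
\begin{enumerate}[(a)]
\item $\ord_D\rho(\Phi)\geq k$ and $\ini_k\rho(\Phi)=\mu_{a,b}\otimes c$;
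\item $\Phi$ is a polynomial in $Z$, with coefficients depending on $(\Omega_1,\Omega_2)$, homogeneous of degree $a$ in the first row and of degree $b$ in the second row.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a+b=k$. By Noether's theorem, $c$ is a combination of monomials $\eta_{j_1}\cdots\eta_{j_k}$ with coefficients in $\cO_{S_1\times S}$. Extend the coefficients to functions of $(\Omega_1,\Omega_2)$, and replace each monomial by
$$c_1^{-k}\,Z_{1j_1}\cdots Z_{1j_a}Z_{2j_{a+1}}\cdots Z_{2j_k}.$$
By \eqref{EQ:INZ}, the result has the required properties.

Let $a+b=k-1$, so that $k\geq3$. By Nakayama's lemma, $\gamma$ is surjective near $C$. Together with Noether's theorem, this shows that $c$ is a combination of products $\gamma(\eta_j\wedge\eta_l)\,\eta_{j_1}\cdots\eta_{j_{k-3}}$. We proceed as before, using the minor in \eqref{EQ:INMINOR} for the first factor.
\end{proof}

\begin{proposition}
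\label{PROP:ONETAIL}
Let $C_1$ be smooth. If $e=1$, or if $e=2$ and $\gamma_C$ is surjective, then $\rho$ is surjective.
\end{proposition}

\begin{proof}
Every germ of $V_k\boxtimes W_k$ is the leading term of an element of $\rho(\cO)$. For $e=2$ this is Lemma \ref{LEM:MONOMIALS}. For $e=1$ the bundle $V_k$ is generated by $\omega_1^k$, and it follows in the same way from \eqref{EQ:INZ} and Noether's theorem. So, by subtracting elements of $\rho(\cO)$, we can make the order along $D$ of any $f\in R$ arbitrarily large. We conclude by Lemma \ref{LEM:APPROX}.
\end{proof}

\subsection{Two elliptic tails}

Let now $C_1=E_1\cup E_2$ be a union of two elliptic curves, framed so that $x_1$ is diagonal. The fibre $F$ is no longer contained in $D$, and the sections \eqref{EQ:MONOMIALS} no longer generate $V_k$. The additional component of $F$ will provide the missing control.

Write $\Omega_1=\left(\begin{smallmatrix}\tau_1&\tau\\ \tau&\tau_2\end{smallmatrix}\right)$. For $i=1,2$, let $D_i\subset\cX_g$ be the boundary divisor on which the $i$-th handle is split off as an elliptic tail. Attaching two elliptic tails to the curves of $S$ gives an open subset
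$$\Sigma\simeq U\times(\cC\times_S\cC)$$
of $D_1\cap D_2$, where $U\subset\fh_1^2$ is a small neighborhood of $(E_1,E_2)$. We have
$$F=(F\cap\Sigma)\cup(F\cap D),\qquad F\cap\Sigma=C\times C,\qquad F\cap D=C_1\times C .$$
The divisors $D,D_1,D_2$ are transverse, and $\Delta=\Sigma\cap D$ is the diagonal of $\Sigma$. The conormal bundle of $\Sigma$ is
\begin{equation}
\label{EQ:CONORMAL}
\cO_\Sigma(-D_1)\oplus\cO_\Sigma(-D_2)\simeq(\mathrm{pr}_1^*K)(\Delta)\oplus(\mathrm{pr}_2^*K)(\Delta).
\end{equation}
Indeed, the two summands on the right are the cotangent line bundles of $\cX_{h,2}$, and those of the elliptic tails are trivialized by the normalized differentials.

The function $\tau$ vanishes on both $D_1$ and $D_2$, so $\ord_\Sigma\tau\geq2$. The function $Z_{ij}$ vanishes on $D_i$. By \eqref{EQ:INZ}, applied to the divisor $D_i$ and extended by continuity, its class in \eqref{EQ:CONORMAL} is the section $c_1\mathrm{pr}_i^*\eta_j$ of $\mathrm{pr}_i^*K\subset(\mathrm{pr}_i^*K)(\Delta)$.

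\begin{proposition}
\label{PROP:TWOTAILS}
If $C_1=E_1\cup E_2$ and $\gamma_C$ is surjective, then $\rho$ is surjective.
\end{proposition}

This follows from the next lemma by induction on $n$, using Lemma \ref{LEM:APPROX} at a point of $C\times C$.

\begin{lemma}
\label{LEM:TWOSTEPS}
Assume that $\gamma_C$ is surjective. If $f\in R$ and $\ord_\Sigma f\geq n$, there is $\Phi\in\cO$ such that $\ord_\Sigma(f-\rho(\Phi))\geq n+1$.
\end{lemma}

\begin{proof}
The proof has two steps. We first reduce to the case $\ord_Df\geq n$, and then we remove the leading term along $\Sigma$.

\smallskip
\textit{Step 1.} We need local coordinates along $\Delta$. Since $\cX_2\simeq\fh_2$, the functions $\tau_1,\tau_2,\tau$ are coordinates on $S_1$, and the singular curves are given by $\tau=0$. Near the node of $C_1$, the manifold $\cC_1$ has coordinates $\tau_1,\tau_2,s_1,s_2$ with $s_1s_2=\tau$. We number them so that $D\cap D_i=\{s_i=0\}$. Thus $s_i$ is a coordinate on $E_i$, and $\Delta\subset D$ is given by $s_1=s_2=0$. The bundle $K_1$ is the relative dualizing sheaf, with local generator $\kappa=ds_1/s_1=-ds_2/s_2$.

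On a singular fibre, $\omega_i$ is a nowhere vanishing holomorphic form on the $i$-th component and is zero on the other. Therefore $\omega_i=s_iu_i\kappa$, with $u_i$ a unit. Using the derivation $\partial=s_1\partial_{s_1}-s_2\partial_{s_2}$ dual to $\kappa$, we find
$$w=s_1s_2\,(-2u_1u_2+u_1\partial u_2-u_2\partial u_1)\,\kappa^3 .$$
The factor in brackets is a unit, because $\partial u_i$ vanishes at the node. Hence, in both cases of \eqref{EQ:MONOMIALS},
\begin{equation}
\label{EQ:LOCALFORM}
\mu_{a,b}=s_1^as_2^b\cdot(\text{unit})\cdot\kappa^k .
\end{equation}

Assume that $k=\ord_Df<n$. The sections \eqref{EQ:MONOMIALS} are a frame of $V_k$ outside $\tau=0$, so by Cramer's rule we can write
\begin{equation}
\label{EQ:SUM}
\ini_k(f)=\sum\tau^{j(a,b)}\,\mu_{a,b}\otimes c_{a,b}.
\end{equation}
Here the sum runs over some of the pairs in \eqref{EQ:MONOMIALS}, $j(a,b)\in\bZ$, and $c_{a,b}$ is a germ of $\cO_{S_1}\boxtimes W_k$ not divisible by $\tau$.

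Expand the summands as Laurent series in $s_1,s_2$. By \eqref{EQ:LOCALFORM}, the part of lowest total degree of a summand is $s_1^{a+j}s_2^{b+j}$ times a non zero section on $\Delta$, where $j=j(a,b)$. These monomials are pairwise distinct. Indeed, the difference $a-b$ of the exponents determines $(a,b)$, since $a+b\in\{k-1,k\}$. So they cannot cancel in \eqref{EQ:SUM}.

On the other hand, $\ord_\Sigma f\geq n$ and $D$ is transverse to $\Sigma$, so $\ini_k(f)$ vanishes to order at least $n$ along $\Delta$. Every summand of \eqref{EQ:SUM} therefore satisfies
$$a+b+2j\geq n>k\geq a+b ,$$
and in particular $j>0$.

Let $\Phi_{a,b}$ be given by Lemma \ref{LEM:MONOMIALS} for $\mu_{a,b}\otimes c_{a,b}$, and set $\Psi=\sum\tau^{j(a,b)}\Phi_{a,b}\in\cO$. By part (a) of that lemma, $\ord_D(f-\rho(\Psi))>k$. By part (b), each summand of $\Psi$ has order at least $2j+a+b\geq n$ along $\Sigma$, so $\ord_\Sigma(f-\rho(\Psi))\geq n$. After finitely many such corrections we reach $\ord_Df\geq n$.

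\smallskip
\textit{Step 2.} Assume that $\ord_\Sigma f\geq n$ and $\ord_Df\geq n$. By \eqref{EQ:CONORMAL}, the class of $f$ in the $n$-th symmetric power of the conormal bundle of $\Sigma$ is a section of
$$\bigoplus_{a+b=n}(\mathrm{pr}_1^*K^a\otimes\mathrm{pr}_2^*K^b)(n\Delta)$$
defined near $C\times C$. Since $D$ is transverse to $\Sigma$ and $\ord_Df\geq n$, this section vanishes to order at least $n$ along $\Delta$. By the K\"unneth formula, it is then a germ of section of $\bigoplus_{a+b=n}W_a\otimes W_b$ on $U\times S$.

By Noether's theorem, such a germ is a homogeneous polynomial of degree $n$ in the $\mathrm{pr}_i^*\eta_j$, with coefficients in $\cO_{U\times S}$. Extend the coefficients to functions of $(\tau_1,\tau_2,\Omega_2)$ and replace $\mathrm{pr}_i^*\eta_j$ by $c_1^{-1}Z_{ij}$. We obtain $\Phi\in\cO$ such that $\rho(\Phi)$ and $f$ have the same class, as required.
\end{proof}

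\subsection{Proof of Theorem \ref{THM:MAIN} and the coarse Torelli locus}

\begin{proof}[Proof of Theorem \ref{THM:MAIN}]
We start with two loci of non normal points. In genus $3$ and $4$ the source of the Wahl map has dimension $3$ and $6$, while the target has dimension $10$ and $15$. A general curve of these genera has no non trivial automorphisms. So, by Proposition \ref{PROP:WAHL},
\begin{equation}
\label{EQ:LOWGENUS}
\cA_2\times\sT_3\subset\sT_5\quad\text{and}\quad\cA_2\times\sT_4\subset\sT_6\quad\text{consist of non normal points.}
\end{equation}
We now distinguish four cases. The statement is invariant under $\Sp(2g,\bZ)$, so we may take $x$ block diagonal according to the factors of $A$.

Let $h=g$. By \cite[Section 3]{OS}, the map $\cX_g/\sigma\to\fh_g$ is an embedding on the locus of smooth curves. Hence $\cJ_g$ is normal at $x$.

Let $h=g-1$, so that $h\geq4$. If $C$ is not hyperelliptic, $\cJ_g$ is normal at $x$ by Proposition \ref{PROP:ONETAIL} and Lemma \ref{LEM:CRITERION}(a). If $C$ is hyperelliptic, $\sT_g$ is not normal at $[A]$ by Proposition \ref{PROP:HYPER}, and so $\cJ_g$ is not normal at $x$.

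Let $h=g-2$, so that $h\geq3$. If $C$ is hyperelliptic, the image of $\gamma_C$ is fixed by the hyperelliptic involution while $\eta_1^3$ is not, so $\gamma_C$ is not surjective. In this case $\sT_g$ is not normal at $[A]$, by Proposition \ref{PROP:HYPER} if $h\geq4$ and by \eqref{EQ:LOWGENUS} if $h=3$. If $C$ is not hyperelliptic and $\gamma_C$ is not surjective, Proposition \ref{PROP:WAHL} applies. If $\gamma_C$ is surjective, $\cJ_g$ is normal at $x$ by Propositions \ref{PROP:ONETAIL} and \ref{PROP:TWOTAILS} and Lemma \ref{LEM:CRITERION}(a).

Let $h\leq g-3$. We show that $\sT_g$ is not normal at $[A]$. If $h\geq3$, this is Proposition \ref{PROP:PARITY}. Otherwise all the factors of $A$ have dimension $1$ or $2$. If $g\geq7$, a product of some of them has dimension $3$ or $4$, and Proposition \ref{PROP:PARITY} applies again. If $g=5$ or $g=6$, a product of some of them has dimension $2$, and we use \eqref{EQ:LOWGENUS}.
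\end{proof}

\begin{theorem}
\label{THM:COARSE}
For $g\leq4$, both $\cJ_g$ and $\sT_g$ are normal. For $g\geq5$ the following hold.
\begin{enumerate}[(a)]
\item The criterion of Theorem \ref{THM:MAIN} is valid for $\sT_g$, except possibly when $h=g-2$, the curve $C$ is not hyperelliptic, $\Aut(C)$ is not trivial and $\gamma_C$ is not surjective.
\item The non normal locus of $\sT_g$ has dimension $3g-6$. Its components of this dimension are the $\sT_e\times\sT_{g-e}$ with $3\leq e\leq g/2$ and, exactly when $g\leq11$ or $g=13$, the locus $\cA_2\times\sT_{g-2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $g\leq3$ we have $\cJ_g=\fh_g$. For $g=4$, the locus $\cJ_4$ is a reduced hypersurface of dimension $9$. It is smooth outside the hyperelliptic Jacobians and the products, which form a subset of dimension $7$. So it is normal by Serre's criterion, and the same holds for $\sT_4$.

(a) Normal points of $\cJ_g$ map to normal points of $\sT_g$. In the proof of Theorem \ref{THM:MAIN}, non normality was always established for $\sT_g$ itself, except where Proposition \ref{PROP:WAHL} is applied to a curve with non trivial automorphisms.

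(b) By (a), the non normal locus is contained in the union of the irreducible loci $\sT_e\times\sT_{g-e}$ with $2\leq e\leq g/2$, of dimension $3g-6$, and of the locus of products of an elliptic curve with a hyperelliptic Jacobian, of dimension $2g-2<3g-6$. It contains the loci with $e\geq3$. It contains the one with $e=2$ if and only if the Wahl map of a general curve of genus $h=g-2$ is not surjective.

This is the case for $h\leq9$, since then $\binom h2<5h-5$. It is also the case for $h=11$, since a general curve of genus $11$ is a hyperplane section of a K3 surface \cite{MM} and Wahl's theorem \cite{Wah} applies. For $h=10$ and $h\geq12$ the Wahl map of a general curve is surjective, by Ciliberto, Harris and Miranda \cite{CHM}. The resulting list is not empty for any $g\geq5$.
\end{proof}

\subsection{Teichm\"uller and Siegel modular forms}

Denote by $\mathrm{Tm}_k$ the space of Teichm\"uller modular forms of genus $g$ and weight $k$, and by $\mathrm{Sg}_k\subset\mathrm{Tm}_k$ the subspace of pull-backs of Siegel modular forms for $\Sp(2g,\bZ)$. By \cite{BB}, there are an integer $m>0$ and an ample line bundle $\mathcal L$ on $\ASat$ such that $H^0(\mathcal L^n)$ is the space of Siegel modular forms of weight $mn$, for all $n\geq1$.

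\begin{theorem}
\label{THM:FORMS}
Let $g\geq5$. For $n$ large, $\dim(\mathrm{Tm}_{mn}/\mathrm{Sg}_{mn})$ is a polynomial in $n$ of degree $3g-6$.
\end{theorem}

\begin{proof}
Set $Y=\TSat$, let $\nu:Y'\to Y$ be the normalization, and consider the exact sequence
$$0\to\cO_Y\to\nu_*\cO_{Y'}\to\mathcal Q\to0 .$$
By \cite{OS}, the coarse moduli space $\cM_g$ is a normal open subset of $Y$. Its complement has dimension $3g-5$, that is, codimension $2$. Hence sections of $\mathcal L^n$ on $\cM_g$ extend to $Y'$, and $\mathrm{Tm}_{mn}=H^0(Y',\nu^*\mathcal L^n)$.

For $n$ large, Serre vanishing gives $\mathrm{Sg}_{mn}=H^0(Y,\mathcal L^n)$ and
$$\mathrm{Tm}_{mn}/\mathrm{Sg}_{mn}\simeq H^0(Y,\mathcal Q\otimes\mathcal L^n).$$
The dimension of this space is eventually a polynomial in $n$, whose degree is the dimension of the support of $\mathcal Q$. This support is the non normal locus of $Y$. Its intersection with $\sT_g$ has dimension $3g-6$ by Theorem \ref{THM:COARSE}(b). The rest is contained in $Y\setminus\sT_g$, which parametrizes products of Jacobians of total dimension at most $g-1$ and has dimension $3g-6$. So the degree is $3g-6$.
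\end{proof}

\end{document}
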